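# Universality of the phase transition in three-dimensional loop percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the clusters of the Poisson ensemble of loops of a symmetric random walk on $\mathbb Z^3$ whose steps are spread over a box of radius $L$. We prove that, once $L$ is large, the critical intensity depends neither on $L$ nor on the step distribution: it is exactly the critical intensity of the Brownian loop soup in $\mathbb R^3$.

For a given intensity, which may be the critical one, and a fixed large $L$, the connectivity of the lattice model converges under rescaling to that of the Brownian soup. In the sub-critical phase the clusters converge as well, and the one-arm exponent exists and equals the Brownian one.

These results come from one inequality, valid on all scales. Two sets are no more likely to be connected by lattice loops than their $CL$-neighbourhoods are by Brownian loops of the same intensity.

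## 1 Introduction

Let $D$ be a symmetric probability distribution on $\mathbb Z^3\setminus\{0\}$. Give each based loop $(x_1,\dots,x_n)$, $n\ge2$, the weight
$$\mu(x_1,\dots,x_n)=\frac1n\,D(x_2-x_1)\cdots D(x_n-x_{n-1})D(x_1-x_n),$$
and let $\mathcal L_\alpha$ be the Poisson ensemble of intensity $\alpha\mu$. Two loops are in the same cluster if they are linked by a finite chain of loops in which consecutive loops share a vertex. We write $A\overset{\mathcal L_\alpha}{\longleftrightarrow}A'$ if some cluster visits both $A$ and $A'$. The critical intensity $\alpha_c(D)$ is the infimum of those $\alpha$ for which there is an infinite cluster.

Fix $M\ge1$. We call $D$ *$L$-spread-out* if it is invariant under permutations and sign changes of the coordinates, and
$$M^{-1}L^{-3}\,1_{\{0<\|x\|_\infty\le L/M\}}\le D(x)\le ML^{-3}\,1_{\{0<\|x\|_\infty\le L\}}.\tag{1.1}$$
The main example is simple random walk on the graph that joins all pairs of points of $\mathbb Z^3$ at $\ell^\infty$-distance at most $L$.

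Loop percolation was introduced by Le Jan and Lemaire [LL]. For the nearest-neighbour walk on $\mathbb Z^d$, $d\ge3$, Chang and Sapozhnikov [CS] and Lupu [Lu1] showed that the phase transition is non-trivial. The supercritical phase was studied by Chang [Ch]. It was found in [CS] that in dimension three the decay of the one-arm probability depends on $\alpha$. The first open problem of that paper asks whether a one-arm exponent exists and what its value is.

The continuum counterpart is the Brownian loop soup $\mathcal B_\alpha$ of Lawler and Werner [LW]. It is the Poisson ensemble of intensity $\alpha\nu$, where
$$\nu=\int_{\mathbb R^3}dx\int_0^\infty\frac{dt}{t\,(2\pi t)^{3/2}}\;\mathbb P^{x,x;t}$$
and $\mathbb P^{x,x;t}$ is the law of the Brownian bridge. Its clusters are defined through finite chains of intersecting loops. Put
$$p_\alpha(r)=\mathbb P\big[B(0,1)\overset{\mathcal B_\alpha}{\longleftrightarrow}\partial B(0,r)\big],\qquad I_0=\{\alpha>0:\lim_{r\to\infty}p_\alpha(r)=0\},\qquad\alpha_*=\sup I_0 .$$
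We use the following results of Jego and Lupu [JL] and of Gao [Ga].

- **(B1)** $0<\alpha_*<\infty$ [JL, Theorem 1.2].
- **(B2)** For $\alpha\in I_0$ there is $\xi(\alpha)\in(0,1)$ such that $p_\alpha(r)\asymp r^{-\xi(\alpha)}$ for $r\ge2$ [Ga, Theorem 1.2]. The exponent was constructed in [JL, CD1].
- **(B3)** $\alpha_*$ is the threshold for the existence of an unbounded cluster. For $\alpha>\alpha_*$, the loops contained in a given connected open set almost surely form a single cluster [Ga, Theorem 1.7].

Our main result identifies the lattice threshold.

**Theorem 1.1.** *There is $L_0=L_0(M)$ such that for all $L\ge L_0$ and all $L$-spread-out $D$,*
$$\alpha_c(D)=\alpha_* .$$

The equality holds for each finite $L\ge L_0$, although percolation thresholds usually depend on the lattice. Two related identities are known. The thresholds of the discrete and Brownian soups in the half-plane agree [Lu2, SW], and the threshold on transient quasi-transitive metric graphs does not depend on the graph [Lu1, CDL]. In both cases the value is $\frac12$, and the lattice proof uses the Gaussian free field, which is coupled to the loops at that intensity only. No formula for $\alpha_*$ is known.

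Convergence of macroscopic loops gives lower bounds on lattice connection probabilities, and with (B3) it gives $\alpha_c(D)\le\alpha_*$. The difficulty is the opposite bound, since small loops could create connections that the Brownian soup does not have. The next theorem excludes this. Here $A^{+r}$ is the closed $r$-neighbourhood of $A$.

**Theorem 1.2.** *Let $\alpha_0\in(0,1)$. There are $C=C(M)$ and $L_0=L_0(M,\alpha_0)$ such that for $L\ge L_0$, every $L$-spread-out $D$, every $\alpha\in[\alpha_0,1/\alpha_0]$ and all $A,A'\subset\mathbb R^3$,*
$$\mathbb P\big[A\overset{\mathcal L_\alpha}{\longleftrightarrow}A'\big]\le\mathbb P\big[A^{+CL}\overset{\mathcal B_\alpha}{\longleftrightarrow}A'^{+CL}\big].$$

There is no error term and no change of intensity, so the inequality also determines the scaling limit. Let $\mathcal K_n\subset\mathbb R^3\times\mathbb R^3$ be the set of pairs of points visited by a common cluster of $n^{-1}\mathcal L_\alpha$. Let $\mathcal K$ be the closure of the corresponding set for $\mathcal B_\alpha$. We use the coupling of Lemma 7.1, in which every Brownian loop $\ell$ is the limit of a loop $\ell^n$ of $n^{-1}\mathcal L_\alpha$.

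**Theorem 1.3.** *Let $D$ and $\alpha$ be as in Theorem 1.2. The following hold in probability as $n\to\infty$.*

*a) $\mathcal K_n\to\mathcal K$ in the Fell topology on closed sets.*

*b) If $\alpha\in I_0$, the cluster of $\ell^n$ converges in Hausdorff distance to the closure of the cluster of $\ell$. The loops $\ell_1^n,\ell_2^n$ are asymptotically in the same cluster if and only if $\ell_1,\ell_2$ are. Every macroscopic lattice cluster contains a macroscopic loop, in the sense of (7.2) below.*

The limit does not depend on $D$, and it is invariant under Möbius maps [JL]. The closest earlier result is that of Cai and Ding [CD2], who constructed the scaling limit of the metric graph clusters at $\alpha=\frac12$. Contrary to a prediction of Werner [We], their limit glues distinct Brownian clusters together. Theorem 1.3 shows that no such gluing occurs for the discrete loops of a spread-out walk. The planar analogue is due to Lupu [Lu3].

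Our last result answers the question from [CS] for spread-out walks.

**Theorem 1.4.** *Let $D$ and $\alpha$ be as in Theorem 1.2, with $\alpha\in I_0$. Then*
$$n^{-\xi(\alpha)-o(1)}\le\mathbb P\big[0\overset{\mathcal L_\alpha}{\longleftrightarrow}B(0,n)^c\big]\le C(D,\alpha)\,n^{-\xi(\alpha)} .$$

Theorems 1.2 and 1.3 a) apply at the critical point. Theorems 1.3 b) and 1.4 apply below it, and also at it if $\alpha_*\in I_0$, a question that we do not address. For the nearest-neighbour walk our arguments give only $\alpha_c\le\alpha_*$.

We now describe the proof of Theorem 1.2. Two lattice loops passing through the same box of side $L$ share a vertex there with probability of order $L^{-3}$. An interpolation in the manner of Aizenman and Grimmett [AG] therefore replaces shared vertices by a sparse random family of balls, which we call hubs. Small Brownian loops can imitate sparse hubs, even enlarged ones.

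It remains to replace the lattice loops between hubs by Brownian loops. By Russo's formula this reduces to a deterministic inequality for the mass of loops meeting two sets. That mass is a log-determinant [LJ, Du], equal to twice a Gaussian mutual information. At distance $r$, the change from walk to Brownian motion has a relative cost $r^{-2}$, while enlarging the two sets gains almost $r^{-1}$. A single enlargement thus pays for all scales.

*Outline of the paper.* Section 2 collects notation and preliminary facts. Section 3 reduces Theorem 1.2 to four statements, which are proved in Sections 4–6. Section 7 contains the proofs of Theorems 1.1, 1.3 and 1.4. We end with some questions.

## 2 Notation and preliminary results

### 2.1 Notation

We write $B(x,r)$ for the closed Euclidean ball. Constants $c,C$ depend only on $M$ unless stated otherwise.

Let $\sigma^2=\sum_xx_1^2D(x)$, so that $\sigma\asymp L$, and put $\varepsilon=1/\sigma$. In Sections 2–6 the walk lives on $\Lambda=\varepsilon\mathbb Z^3$, and $\varepsilon$ is assumed small. The steps then have identity covariance and length at most a constant $\rho_0$, and $D\le C\varepsilon^3$. The Brownian soup is scale invariant, so this change of unit is harmless.

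Let $g$ be the Green function of the walk, and $g_T$ that of the walk killed on a set $T$. Let $G(x)=1/(2\pi|x|)$. We also write $G$ for convolution with this kernel, and $\operatorname{cap}$ for the associated capacity.

We denote by $\mu[U_1,U_2]$ and $\nu[U_1,U_2]$ the masses of the loops meeting both $U_1$ and $U_2$. If $\tau_V$ is the time a Brownian loop spends in $V$, put
$$\Phi(V_1,V_2)=\int(1-e^{-\tau_{V_1}})(1-e^{-\tau_{V_2}})\,d\nu .$$
Let $\beta$ be a Brownian bridge from $0$ to $0$ on $[0,1]$, and regard $x+s\beta$ as a loop of duration $s^2$. Then
$$\int F\,d\nu=\frac{2}{(2\pi)^{3/2}}\int dx\int_0^\infty\frac{ds}{s^4}\,\mathbb E[F(x+s\beta)].\tag{2.1}$$

### 2.2 Facts about random walk and Brownian motion

**Lemma 2.1.**

*a) $g(x,y)\le1_{\{x=y\}}+C\varepsilon^3$.*

*b) $|g(x,y)-\varepsilon^3G(x-y)|\le C\varepsilon^3|x-y|^{-3}$ for $|x-y|\ge C$.*

*c) There are a constant $K\ge1$ and a smooth radial probability density $f$ supported in $B(0,K)$ with the following property. For finitely supported $a:\Lambda\to\mathbb R$ and $f_a=\sum_xa(x)f(\cdot-x)$,*
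$$\varepsilon^3\langle f_a,(1+G)f_a\rangle_{L^2}\le\sum_{x,y}a(x)g(x,y)a(y).$$

*Proof.* Let $\mathbb T=[-\pi/\varepsilon,\pi/\varepsilon]^3$ and $\hat D(k)=\sum_xD(x)e^{ik\cdot x}$. Then
$$g(0,x)=\varepsilon^3\int_{\mathbb T}\frac{e^{-ik\cdot x}}{1-\hat D(k)}\frac{dk}{(2\pi)^3}.$$
By (1.1) and Parseval's identity,
$$c\min(1,|k|^2)\le1-\hat D(k)\le\min(2,|k|^2/2),\qquad\int_{\mathbb T}\hat D^2\le C .\tag{2.2}$$
Part a) follows from $1/(1-\hat D)=1+\hat D+\hat D^2/(1-\hat D)$.

For b), let $|x|>6\rho_0$. We may then replace $1/(1-\hat D)$ by $\hat D^6/(1-\hat D)$. Take a smooth $\chi$ supported in the unit ball and equal to $1$ near $0$. The derivatives of $(1-\chi)\hat D^6/(1-\hat D)$ of order at most four are bounded by $C\hat D^2$, so this part contributes $O(\varepsilon^3|x|^{-4})$. The inverse Fourier transform of $2\chi/|k|^2$ is $G(x)+O(|x|^{-3})$.

What remains is $m=\chi\cdot(\hat D^6/(1-\hat D)-2/|k|^2)$. By symmetry, $1-\hat D-|k|^2/2$ vanishes to fourth order at $0$. Hence the derivatives of $m$ of order $j\le4$ are at most $C|k|^{-j}$. Split $m$ smoothly at $|k|=1/|x|$ and integrate the outer part by parts four times. Both parts contribute $O(\varepsilon^3|x|^{-3})$.

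For c), dilate a fixed smooth, radial, compactly supported density until $\hat f(k)^2\le1/(1+10|k|^2)$. Considering $|k|\le2$ and $|k|\ge2$ separately, we get
$$\hat f(k)^2\Big(1+\frac2{|k|^2}\Big)\le\max\Big(\frac2{|k|^2},\frac12\Big)-\frac14\le\frac1{1-\hat D(k)}-\frac14,\qquad k\in\mathbb T .$$
For small $\varepsilon$, the sum of the left side over the translates of $k$ by $(2\pi/\varepsilon)\mathbb Z^3\setminus\{0\}$ is at most $\frac14$. Since $\hat a$ is periodic, c) follows from Plancherel's theorem. ∎

**Lemma 2.2.** *Let $N\ge1$, and let $A_1,A_2\subset B(x,Nr)$ be compact. Brownian motion from $x$ hits $A_1$ before leaving $B(x,2Nr)$ with probability at least $c(N)\operatorname{cap}(A_1)/r$. Moreover,*
$$\mathbb P\big[x+r\beta\text{ meets }A_1\text{ and }A_2\text{ and stays in }B(x,2Nr)\big]\ge c(N)\,r^{-2}\operatorname{cap}(A_1)\operatorname{cap}(A_2).$$

*Proof.* Take $r=1$, and let $q_t$ be the heat kernel killed outside $B(x,2N)$. For $y,y'\in B(x,N)$ and $t\in[\frac16,1]$ we have $q_t(y,y')\ge c(N)$. If $e$ is the equilibrium measure of $A_i$, it follows that
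$$\int_0^{1/3}\!\!\int q_t(y,y')\,e(dy')\,dt\ge c(N)\operatorname{cap}(A_i).$$
Since $Ge\le1$, the strong Markov property bounds the left side by the probability that the killed motion from $y$ hits $A_i$ by time $\frac13$. This proves the first claim. For the second, let the path hit $A_1$ and then $A_2$, each within time $\frac13$. It then returns to $x$ at time $1$ with density at least $c(N)$. ∎

### 2.3 Properties of the loop measures

For a positive definite matrix $\Sigma$ with blocks $\Sigma_{ij}$, $i,j\in\{1,2\}$, put
$$\mathcal I(\Sigma)=\log\frac{\det\Sigma_{11}\det\Sigma_{22}}{\det\Sigma}=-\sum_j\log(1-s_j^2),\tag{2.3}$$
where the $s_j$ are the singular values of $\Sigma_{11}^{-1/2}\Sigma_{12}\Sigma_{22}^{-1/2}$.

Suppose $\Sigma$ is the Gram matrix of bases of two subspaces $E_1,E_2$ of a Hilbert space. Then the $s_j$ are the singular values of the product $P_{E_1}P_{E_2}$ of the orthogonal projections, and we write $\mathcal I(E_1,E_2)$. This quantity increases with each subspace and is at least $\|P_{E_1}P_{E_2}\|^2$.

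**Lemma 2.3.**

*a) Let $T\subset\Lambda$. Take vectors $\varphi_x$ with $\langle\varphi_x,\varphi_y\rangle=g_T(x,y)$, and let $E_U$ be the span of $\{\varphi_x:x\in U\}$. For finite disjoint $U_1,U_2$, the loops that avoid $T$ and meet both $U_1$ and $U_2$ have $\mu$-mass $\mathcal I(E_{U_1},E_{U_2})$.*

*b) Let $V_1,V_2\subset\mathbb R^3$ be compact and disjoint, and let $E_i\subset L^2(V_i)$ be finite-dimensional. For the scalar product $\langle u,(1+G)v\rangle$ we have $\mathcal I(E_1,E_2)\le\Phi(V_1,V_2)$.*

*Proof.* The loops that avoid $T$ and meet $U$ have mass $\log\det(g_T|_{U\setminus T})$; see [LJ, Chapter 4] or [CS, Lemma 2.5]. Part a) follows by inclusion and exclusion.

For b), the compression $G_V$ of $G$ to $L^2(V)$ is positive and Hilbert–Schmidt. The definition of $\nu$ gives $\int\tau_V^k\,d\nu=(k-1)!\operatorname{Tr}G_V^k$ for $k\ge2$. Hence
$$\int(e^{-t\tau_V}-1+t\tau_V)\,d\nu=-\log{\det}_2(1+tG_V)$$
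for small $t>0$, and for all $t>0$ by analyticity. Here $\det_2$ is the regularized determinant. Taking $t=1$ yields
$$\Phi(V_1,V_2)=\log\frac{\det_2(1+G_{V_1})\det_2(1+G_{V_2})}{\det_2(1+G_{V_1\cup V_2})}.$$
If we compress the three operators to $E_1$, $E_2$ and $E_1\oplus E_2$, the traces in $\det_2$ cancel and the right side becomes $\mathcal I(E_1,E_2)$. Now let $E_i$ increase to $L^2(V_i)$. The claim follows from the monotonicity of $\mathcal I$ and the continuity of $\det_2$ in the Hilbert–Schmidt norm. ∎

## 3 Comparison with the Brownian soup: proof of Theorem 1.2

The central step is the following deterministic inequality.

**Proposition 3.1.** *There is $R_0=R_0(M)$ such that for all finite $U_1,U_2\subset\Lambda$ at distance at least $R_0$,*
$$\mu[U_1,U_2]\le\Phi\big(U_1^{+(K+2)},U_2^{+(K+2)}\big).$$

Put $\rho=\rho_0+K+3$ and $R=R_0+2\rho+10$. To each $z\in\mathbb Z^3$ we associate a *hub* with vertex set $Q_z=\Lambda\cap B(z,\rho_0+1)$. Two hubs $z,z'$ are *adjacent* if $|z-z'|\le R$. For $v\in\Lambda$, let $z(v)$ be a nearest point of $\mathbb Z^3$. Then $Q_{z(v)}$ contains $v$ and every vertex one step away from it.

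Let $A,A'$ be bounded. Let $\mathsf A,\mathsf A'$ be the sets of $z\in\mathbb Z^3$ within distance $1$ of $A$ and $A'$, and call these hubs *terminals*. Fix a finite $Z\subset\mathbb Z^3$ containing them.

We define a random graph whose possible nodes are the hubs $z\in Z$ and the vertices $v$ with $z(v)\in Z$. The vertex set of the node $v$ is $\{v\}$. Terminals are always present. Other hubs are present with probability $\lambda$ and vertices with probability $t$, independently of each other and of $\mathcal L_\alpha$. Two present nodes are joined by an edge if they are adjacent hubs, or if a loop of $\mathcal L_\alpha$ meets both their vertex sets. Let $F(t,\lambda)$ be the probability that this graph has a path from $\mathsf A$ to $\mathsf A'$.

**Proposition 3.2.** *There is $C_1=C_1(M,\alpha_0)$ such that $F(1,0)\le F(0,C_1\varepsilon^3)$ for $\alpha\le1/\alpha_0$ and $\varepsilon\le c(M,\alpha_0)$.*

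Call a compact set $\Gamma\subset V^{+3}$ a *trap* for the compact set $V$ if Brownian motion from any $x\in V^{+1}$ hits $\Gamma$ before leaving $B(x,\frac12)$ with probability at least $\frac9{10}$. A finite union of traps is a trap for the union of the corresponding sets.

**Lemma 3.3.** *If $V_1,V_2$ are at distance at least $10$ and $\Gamma_i$ is a trap for $V_i$, then $\Phi(V_1,V_2)\le\nu[\Gamma_1,\Gamma_2]$.*

**Lemma 3.4.** *There is $\lambda_0=\lambda_0(M,\alpha_0)>0$ with the following property for $\alpha\ge\alpha_0$. Using only the loops of $\mathcal B_\alpha$ of diameter at most $1$ and auxiliary randomness, one can declare the hubs present independently with probability $\lambda_0$, and give each present hub $z$ a trap $\Gamma_z$ for $B(z,\rho)$, so that:*

- *$\Gamma_z$ is a finite union of loops from one cluster of $\mathcal B_\alpha$, and this cluster meets $B(z',1)$ for every $z'$ adjacent to $z$;*
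- *adjacent present hubs have the same cluster.*

We first deduce the theorem from these four statements.

*Proof of Theorem 1.2.* In the present units we must show that
$$\mathbb P[A\overset{\mathcal L_\alpha}{\longleftrightarrow}A']\le\mathbb P[A^{+R}\overset{\mathcal B_\alpha}{\longleftrightarrow}A'^{+R}].\tag{3.1}$$
By monotone convergence we may take $A,A'$ bounded. If their distance is less than $2R$, then $A^{+R}\cap A'^{+R}$ contains a ball and the right side is $1$. So assume the distance is at least $2R$. Then no hub of $\mathsf A$ is equal or adjacent to a hub of $\mathsf A'$.

A chain of loops from $A$ to $A'$ gives a path in the graph with $t=1$ as soon as $Z$ is large. Take $\varepsilon$ so small that $C_1\varepsilon^3\le\lambda_0$. By Proposition 3.2, it suffices to bound $F(0,\lambda_0)$ by the right side of (3.1) for every $Z$.

Choose the present non-terminal hubs of $Z$ and their traps by Lemma 3.4, and condition on them. For a terminal $z$, use the trap $\Gamma_z=B(z,\rho+2)$. For a non-empty set $e$ of present hubs, define two finite numbers:

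- $m_0(e)$ is the $\mu$-mass of the loops that meet $Q_z$ for exactly the present hubs $z\in e$;
- $m_1(e)$ is the $\nu$-mass of the loops of diameter greater than $1$ that meet $\Gamma_z$ for exactly the present hubs $z\in e$.

For $s\in[0,1]$, join adjacent present hubs. In addition, independently for each $e$, join all the hubs of $e$ with probability $1-\exp\{-\alpha((1-s)m_0(e)+sm_1(e))\}$. Let $\mathcal C,\mathcal C'$ be the sets of hubs connected to $\mathsf A,\mathsf A'$, and let $\psi(s)$ be the probability that they intersect. Russo's formula gives
$$\psi'(s)=\alpha\,\mathbb E\Big[1_{\{\mathcal C\cap\mathcal C'=\emptyset\}}\sum_{e\text{ meets }\mathcal C\text{ and }\mathcal C'}\big(m_1(e)-m_0(e)\big)\Big].$$

When $\mathcal C$ and $\mathcal C'$ are disjoint, they are at distance more than $R$. Let $U,V,\Gamma$ be the unions of $Q_z$, $B(z,\rho)$, $\Gamma_z$ over $z\in\mathcal C$, and define $U',V',\Gamma'$ likewise. A loop meeting $\Gamma$ and $\Gamma'$ has diameter greater than $1$, so the sum equals $\nu[\Gamma,\Gamma']-\mu[U,U']$. By Proposition 3.1 and Lemma 3.3,
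$$\mu[U,U']\le\Phi(V,V')\le\nu[\Gamma,\Gamma'].$$
Hence $\psi(0)\le\psi(1)$.

The average of $\psi(0)$ is $F(0,\lambda_0)$. The graph with $s=1$ is realized by the loops of $\mathcal B_\alpha$ of diameter greater than $1$, which are independent of the conditioning. Take a shortest path from $\mathsf A$ to $\mathsf A'$ in that graph. Its inner nodes are not terminals. By Lemma 3.4, their traps and the loops giving the edges of the path lie in one Brownian cluster. This cluster meets $A^{+(\rho+3)}$ and $A'^{+(\rho+3)}$, which proves (3.1). ∎

## 4 From vertices to hubs: proof of Proposition 3.2

In this section constants may also depend on $\alpha_0$. Fix a vertex node $v$ such that $z=z(v)$ is not a terminal. Let $\mathbb P_0$ be the law of the graph when $v$ and $z$ are both absent.

Let $\mathcal C,\mathcal C'$ be the sets of nodes connected to $\mathsf A,\mathsf A'$. We say that $\mathcal C$ *sees* $v$ (or $z$) if this node, were it present, would have an edge to $\mathcal C$. Under $\mathbb P_0$, either node is pivotal exactly when $\mathcal C$ and $\mathcal C'$ are disjoint and both see it.

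**Lemma 4.1.** *Let $H$ be one of the events "$\mathcal C'$ sees $v$" and "$\mathcal C'$ sees $z$". Then*
$$\mathbb P_0[\mathcal C\cap\mathcal C'=\emptyset,\ H,\ \mathcal C\text{ sees }v]\le C\varepsilon^3\,\mathbb P_0[\mathcal C\cap\mathcal C'=\emptyset,\ H,\ \mathcal C\text{ sees }z].$$

*Proof of Proposition 3.2.* Apply the lemma twice, exchanging $\mathsf A$ and $\mathsf A'$ the second time. This gives
$$\mathbb P_0[v\text{ pivotal}]\le C\varepsilon^6\,\mathbb P_0[z\text{ pivotal}].$$
If $z$ is present, every loop through $v$ meets $Q_z$, so $v$ is not pivotal. In particular, $v$ is never pivotal when $z(v)$ is a terminal, and otherwise $\mathbb P[v\text{ pivotal}]\le\mathbb P_0[v\text{ pivotal}]$.

Adding $v$ leaves $z$ pivotal unless $v$ itself creates the connection. Therefore, for small $\varepsilon$,
$$\mathbb P[z\text{ pivotal}]\ge\mathbb P_0[z\text{ pivotal}]-\mathbb P_0[v\text{ pivotal}]\ge\tfrac12\mathbb P_0[z\text{ pivotal}].$$
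At most $C\varepsilon^{-3}$ vertices have $z(v)=z$. Russo's formula now gives $\partial_tF\le C_1\varepsilon^3\partial_\lambda F$. Hence $F(1-s,C_1\varepsilon^3s)$ is non-decreasing in $s\in[0,1]$. ∎

*Proof of Lemma 4.1.* Let $T$ be the union of the vertex sets of the nodes of $\mathcal C'$. Condition on the present nodes, on $\mathcal C'$, and on the loops meeting $T$. This determines $H$ and whether $\mathcal C\cap\mathcal C'=\emptyset$, which we assume. The loops avoiding $T$ are still Poisson. They determine $\mathcal C$ and what it sees.

Condition also on the loops avoiding $T\cup Q_z$. Let $\mathcal C_0$ be the set of nodes connected to $\mathsf A$ through these loops and adjacency, and let $U$ be the union of their vertex sets. The unexamined loops are those that avoid $T$ and meet $Q_z$. By Lemma 2.1 a),
$$\mu(\ell\ni v)=\log g(v,v)\le C\varepsilon^3,\qquad\mu(\ell\text{ meets }Q_z)\le C.\tag{4.1}$$
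If $\mathcal C_0$ contains a hub adjacent to $z$, then $\mathcal C$ sees $z$, and it sees $v$ with probability at most $C\varepsilon^3$.

Otherwise $U\cap Q_z=\emptyset$. Let $m\le C$ be the mass of the unexamined loops that meet $U$. Then $\mathcal C$ sees $z$ with probability at least $1-e^{-\alpha m}\ge c\alpha m$.

For $\mathcal C$ to see $v$, some unexamined loop must meet $U$ and some unexamined loop must visit $v$. By (4.1), two different loops do so with probability at most $C\varepsilon^3\alpha m$. It remains to show that the mass $m_v$ of the unexamined loops meeting both $U$ and $v$ is at most $C\varepsilon^3m$.

We may assume $v\notin T$, and we use the notation of Lemma 2.3 a). Put
$$\bar\varphi=\sum_xD(x-v)\varphi_x\in E_{Q_z}.$$
For $u\in U$, the function $g_T(\cdot,u)$ is harmonic at $v$, so $P_{E_U}\varphi_v=P_{E_U}\bar\varphi$. Lemma 2.1 a) gives $\|\bar\varphi\|^2\le C\varepsilon^3$. Since $m=\mathcal I(E_U,E_{Q_z})$,
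$$\|P_{E_U}\varphi_v\|^2\le\|P_{E_U}P_{E_{Q_z}}\|^2\,\|\bar\varphi\|^2\le C\varepsilon^3m .$$
Finally $\|\varphi_v\|\ge1$, so
$$m_v=-\log\big(1-\|P_{E_U}\varphi_v\|^2/\|\varphi_v\|^2\big)\le C\varepsilon^3m.\qquad∎$$

## 5 Loops meeting two sets: proof of Proposition 3.1

Put $U=U_1\cup U_2$ and $V_i=U_i^{+K}$. We take $R_0$ large enough for Lemma 2.1 b) to apply, and at least $2K+10$. For $x,y\in U$, let $\Pi_U(x,y)$ be the probability that the walk from $x$ makes its first return to $U$ at $y$. Then $(g|_U)^{-1}=1-\Pi_U$.

**Lemma 5.1.**
$$\mu[U_1,U_2]\le\Phi(V_1,V_2)+C\varepsilon^3\sum_{x\in U_1,\,y\in U_2}\Pi_U(x,y)\,|x-y|^{-3}.$$

Let $N\ge4$ be a constant, to be fixed in the proof of the next lemma. Tile $\mathbb R^3$ by cubes of side $r$ and put
$$S(r)=\sum_{\Delta,\Delta'}\operatorname{cap}\big((U_1\cap\Delta)^{+K}\big)\operatorname{cap}\big((U_2\cap\Delta')^{+K}\big),$$
where the sum is over pairs of cubes at distance at most $4Nr$.

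**Lemma 5.2.** *For $r\ge C$,*
$$\varepsilon^3\sum_{\substack{x\in U_1,\,y\in U_2\\2Nr\le|x-y|<4Nr}}\Pi_U(x,y)\le\frac{C\,S(r)}r .$$

**Lemma 5.3.** *Let $\Psi=\Phi(V_1^{+2},V_2^{+2})-\Phi(V_1,V_2)$. For $r\ge C$ we have $S(r)\le Cr^{7/2}\Psi$.*

*Proof of Proposition 3.1.* Split the sum in Lemma 5.1 over the powers of two $r\ge R_0/(4N)$. By the other two lemmas, the error term is at most
$$C\sum_rr^{-4}S(r)\le C\Psi\sum_rr^{-1/2}\le CR_0^{-1/2}\,\Psi .$$
The constants do not depend on $R_0$. For large $R_0$ we get $\mu[U_1,U_2]\le\Phi(V_1,V_2)+\Psi=\Phi(V_1^{+2},V_2^{+2})$. ∎

### 5.1 Proof of Lemma 5.1

Let $\Sigma=g|_U$, so that $\mu[U_1,U_2]=\mathcal I(\Sigma)$. Let $\Sigma'$ be the Gram matrix of the functions $\varepsilon^{3/2}f(\cdot-x)$, $x\in U$, for the scalar product $\langle u,(1+G)v\rangle$. These functions are linearly independent, and Lemma 2.3 b) gives $\mathcal I(\Sigma')\le\Phi(V_1,V_2)$.

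By Lemma 2.1 c), $\Sigma'_{ii}\le\Sigma_{ii}$ as quadratic forms. Since $f$ is radial, Newton's theorem gives $\Sigma'(x,y)=\varepsilon^3G(x-y)$ for $x\in U_1$ and $y\in U_2$.

Let $\Sigma''$ have the diagonal blocks of $\Sigma$ and the off-diagonal blocks of $\Sigma'$. Then $\Sigma''\ge\Sigma'>0$. The matrices $\Sigma_{ii}^{-1/2}(\Sigma'_{ii})^{1/2}$ are contractions, so passing from $\Sigma'$ to $\Sigma''$ can only decrease the singular values in (2.3). Thus $\mathcal I(\Sigma'')\le\mathcal I(\Sigma')$.

By the concavity of $\log\det$,
$$\begin{aligned}\mathcal I(\Sigma)-\mathcal I(\Sigma'')&=\log\det\Sigma''-\log\det\Sigma\le\operatorname{Tr}\big(\Sigma^{-1}(\Sigma''-\Sigma)\big)\\&=2\sum_{x\in U_1,\,y\in U_2}\Pi_U(x,y)\big(g(x,y)-\varepsilon^3G(x-y)\big).\end{aligned}$$
Lemma 2.1 b) completes the proof. ∎

### 5.2 Proof of Lemma 5.2

The points $x,y$ in the sum lie in cubes $\Delta,\Delta'$ at distance between $Nr$ and $4Nr$. Fix such cubes, and put $F_1=U_1\cap\Delta$, $F_2=U_2\cap\Delta'$ and $F=F_1\cup F_2$. Note that $\Pi_U\le\Pi_F$ on $F\times F$.

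Let $e_i$ be the equilibrium measure of $F_i$ for the walk, and let $\kappa_i$ be its mass. Let $g_*$ be the maximum of $g$ on $F_1\times F_2$. Lemma 2.1 c) with $a=e_i/\kappa_i$, and Lemma 2.1 b), give
$$\varepsilon^3\kappa_i\le\operatorname{cap}(F_i^{+K})\le Cr,\qquad g_*\le\frac{C\varepsilon^3}{Nr}.$$
Fix $N$ so that $\kappa_ig_*\le\frac12$.

The function $w=(1-\Pi_F)1_{F_1}$ satisfies $gw=1_{F_1}$ on $F$. It is non-negative on $F_1$, with sum $m_1$ say. It is non-positive on $F_2$, with sum $-m_2$, where by symmetry $m_2=\sum_{F_1\times F_2}\Pi_F$. Integrating $gw=1_{F_1}$ against $e_2$ and $e_1$ gives
$$m_2\le\kappa_2g_*m_1,\qquad m_1\le\kappa_1+\kappa_1g_*m_2 .$$
Hence $m_2\le2\kappa_1\kappa_2g_*$, and so
$$\varepsilon^3m_2\le Cr^{-1}\operatorname{cap}(F_1^{+K})\operatorname{cap}(F_2^{+K}).$$
It remains to sum over the pairs of cubes. ∎

### 5.3 Proof of Lemma 5.3

We take a loop that meets both sets and shrink it until it just misses one of them.

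Put $h=r^{1/25}$. Let $\mathcal H$ be the event that $|\beta_u-\beta_{u'}|\le h|u-u'|^{10/21}$ for all $u,u'\in[0,1]$. The Hölder norm has moments of all orders, so $\mathbb P[\mathcal H^c]\le Cr^{-3}$.

Each non-zero term of $S(r)$ is at least $c$, because both sets in it contain a unit ball. For large $r$, we may therefore include $\mathcal H$ in the event of Lemma 2.2 at the cost of a factor $\frac12$. Integrate over $x\in\Delta$ and sum over the pairs of cubes. Each cube is in boundedly many pairs, so
$$\int dx\ \mathbb P[\mathcal H,\ x+r\beta\text{ meets }V_1\text{ and }V_2]\ge c\,r\,S(r).\tag{5.1}$$

Fix $x$ and $\beta$ as in (5.1), and put $d(s)=\max_i\operatorname{dist}(x+s\beta,V_i)$. This function is $h$-Lipschitz, with $d(0)\ge1$ and $d(r)=0$. So the set of $s\in(0,r)$ with $0<d(s)<1$ has measure at least $1/h$.

For such $s$, the loop $x+s\beta$ misses one of $V_1,V_2$ and contributes nothing to $\Phi(V_1,V_2)$. It comes within distance $1$ of both sets, which forces $sh\ge1$. By the Hölder bound, it spends time at least
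$$s^2(sh)^{-21/10}\ge r^{-1/5}$$
in each $V_i^{+2}$. Its contribution to the integrand of $\Psi$ is thus at least $cr^{-2/5}$.

That integrand is non-negative for all loops. By (2.1) and (5.1),
$$\Psi\ge c\,r^{-4}\,h^{-1}\,r^{-2/5}\cdot r\,S(r)\ge c\,r^{-7/2}S(r).\qquad∎$$

## 6 Traps: proofs of Lemmas 3.3 and 3.4

### 6.1 Proof of Lemma 3.3

Let $\Gamma$ be a trap for $V$, and let $Y$ be a compact set disjoint from $V^{+3}$. Consider Brownian motion killed at rate $n$ in $Y$. Let $G^\Gamma$ be its Green function when it is also killed on hitting $\Gamma$. Let $G^V$ be its Green function when it is instead also killed at rate $1$ in $V$. We claim that
$$G^\Gamma\le G^V\quad\text{almost everywhere on }Y\times Y.\tag{6.1}$$

Run the motion until it is at a point $x\in V^{+1}$, then until it leaves $B(x,1)$, and repeat. Call the second stage a hop. Hops avoid $Y$, and the killing in $V$ occurs only during hops. Let $u_x$ be the uniform law on $\partial B(x,1)$.

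The duration of a hop has mean $\frac13$ and is independent of its endpoint. With killing in $V$, the sub-probability law of the endpoint is therefore at least $\frac23u_x$. With killing on $\Gamma$ it is at most $\frac6{10}u_x$, since the exit law from any point of $B(x,\frac12)$ is at most $6u_x$. By the strong Markov property, the motion killed on $\Gamma$ spends no more expected time in any Borel subset of $Y$ than the motion killed in $V$. This proves (6.1).

Put Poisson points at rate $n$ on the time that a loop spends in $Y$. Let $\pi_k=e^{-n\tau_Y}(n\tau_Y)^k/k!$ be the probability of $k$ points. Cutting the loop at these points gives, for $k\ge2$,
$$\int\pi_k\,1_{\{\ell\cap\Gamma=\emptyset\}}\,d\nu=\frac{n^k}k\int_{Y^k}G^\Gamma(y_1,y_2)\cdots G^\Gamma(y_k,y_1)\,dy .$$
The same identity holds with $e^{-\tau_V}$ on the left and $G^V$ on the right. Since $\int\pi_k\,d\nu<\infty$, (6.1) implies
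$$\int\pi_k\,(1-e^{-\tau_V})\,d\nu\le\int\pi_k\,1_{\{\ell\cap\Gamma\ne\emptyset\}}\,d\nu .$$

Multiply by $1-(1-\frac1n)^k$, or by $1$, sum over $k\ge2$, and let $n\to\infty$. The loops meeting both $Y$ and $V^{+3}$ have finite mass, so dominated convergence gives
$$\int W\,(1-e^{-\tau_V})\,d\nu\le\int W\,1_{\{\ell\cap\Gamma\neq\emptyset\}}\,d\nu\quad\text{for }W=1-e^{-\tau_Y}\text{ and for }W=1_{\{\tau_Y>0\}}.$$
Use the first case with $V=V_1$ and $Y=V_2$. Then use the second with $V=V_2$ and $Y=\Gamma_1^{+\delta}$, and let $\delta\to0$. We obtain
$$\Phi(V_1,V_2)\le\int1_{\{\ell\cap\Gamma_1\ne\emptyset\}}(1-e^{-\tau_{V_2}})\,d\nu\le\nu[\Gamma_1,\Gamma_2].\qquad∎$$

### 6.2 Proof of Lemma 3.4

Let $a\le\frac1{24}$ be a small constant with $1/a$ an integer. A *bead* at $y\in a\mathbb Z^3$ is a loop contained in $B(y,a/3)$ with capacity at least $c_0a$. For a suitable absolute constant $c_0$, the beads at $y$ have finite positive mass, which does not depend on $a$. At each site that has beads in $\mathcal B_\alpha$, choose one.

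A *link* is a loop of diameter at most $24a$ that meets $B(y,a/3)$ and $B(y',a/3)$ for some nearest neighbours $y,y'\in a\mathbb Z^3$. Label each link independently by a uniformly chosen ordered pair $(y,y')$ with this property. The number of choices is bounded, and no link is a bead.

Call $y$ *good* if it has a bead and, for every neighbour $y'$ with a bead, some link labelled $(y,y')$ meets the two chosen beads. The beads of neighbouring good sites are in the same cluster.

Given the beads, the sites that have one are good independently. By Lemma 2.2 and (2.1), each is good with probability at least $c(\alpha_0)$. After discarding some good sites at random, we may assume that the sites are good independently with a fixed probability $q=q(\alpha_0)>0$.

Let $m$ bound the number of points of $\mathbb Z^3$ in a ball of radius $R$. Take independent Bernoulli variables $\omega_{z,y}$ of parameter $q/m$, for $z\in\mathbb Z^3$ and $y\in a\mathbb Z^3\cap B(z,R)$. The events $\{\omega_{z,y}=1\text{ for some }z\}$ are independent in $y$ and have probability at most $q$. We can therefore couple them so that each implies that $y$ is good.

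Declare $z$ present if $\omega_{z,y}=1$ for all $y\in a\mathbb Z^3\cap B(z,R)$. The hubs are then present independently, with a probability $\lambda_0(M,\alpha_0)>0$.

If $z$ is present, the beads at all the sites of $B(z,R)$ belong to one cluster. These sites include every $z'$ adjacent to $z$. Let $\Gamma_z$ be the union of the beads at the sites of $B(z,\rho+2)$. The two listed properties follow.

Finally, Brownian motion from $x\in B(z,\rho+1)$ makes at least $c/a$ successive displacements of length $4a$ before leaving $B(x,\frac12)$. By Lemma 2.2, during each of them it hits the nearest bead with conditional probability at least $c$. So $\Gamma_z$ is a trap if $a$ is small enough. ∎

## 7 Threshold, scaling limit and one-arm exponent

We return to the lattice $\mathbb Z^3$ and fix $D$. Constants may now depend on $D$ and $\alpha$. We use the standard estimates for a fixed finite-range walk, for which see [LaL].

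### 7.1 Macroscopic loops

In $n^{-1}\mathcal L_\alpha$, give each step the duration $\sigma^2/n^2$. Let $\mathcal W_\delta$ be the set of loops based in $B(0,1/\delta)$ with duration in $(\delta,1/\delta)$.

**Lemma 7.1.** *The ensembles $n^{-1}\mathcal L_\alpha$ and $\mathcal B_\alpha$ can be coupled so that, for every $\delta>0$ and with probability tending to $1$, their loops in $\mathcal W_\delta$ are in a bijection $\ell\mapsto\ell^n$. The loop $\ell^n$ converges to $\ell$ uniformly. If $\ell_1$ and $\ell_2$ intersect, then $\ell_1^n$ and $\ell_2^n$ share a vertex with probability tending to $1$.*

*Proof.* By the local limit theorem and the invariance principle for bridges, the rescaled measure $\mu$ restricted to $\mathcal W_\delta$ converges weakly to the restriction of $\nu$. Skorokhod's representation gives the coupling. Stronger versions for simple random walk are in [LT, SS].

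For the last claim we use the usual hittability argument, as in [La, SS]. The first three quarters of a bridge have a bounded density with respect to the walk, and so do the last three quarters read backwards. It is thus enough to consider two independent rescaled walks $X,X'$ and times $t_0,t_0'>0$. We must show that
$$\mathbb P\big[\operatorname{dist}(X[0,t_0],X'[0,t_0'])\le u,\ \ X[0,\tfrac32t_0]\cap X'[0,\tfrac32t'_0]=\emptyset\big]\to0$$
as $n\to\infty$ and then $u\to0$.

For $t\in u^3\mathbb Z\cap[0,t_0]$ and $r=8^j\in[4u,\sqrt u]$, consider the piece of $X$ after time $t$ between its first exits from $B(X_t,r)$ and $B(X_t,2r)$. Call $r$ good for $t$ if this piece has rescaled capacity at least $c_1r$. By Markov's inequality for the energy of the occupation measure, this has conditional probability arbitrarily close to $1$, given the past, if $c_1$ is small.

For a suitable $c_1$, a union bound over $t$ now shows that the following hold with probability tending to $1$:

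- for every $t$, at least half of the radii are good;
- all the pieces end before time $\frac32t_0$;
- $X$ moves by less than $u$ between consecutive values of $t$.

Fix such an $X$. When $X'$ first comes within distance $u$ of $X[0,t_0]$, it is within $2u$ of some $X_t$. For each good $r$, it hits the corresponding piece between its exits from $B(X_t,r)$ and $B(X_t,4r)$ with conditional probability at least $c$. There are at least $c\log(1/u)$ good radii, and the time needed tends to $0$ in probability. ∎

### 7.2 Proof of Theorem 1.1

Choose $\alpha_0$ with $\alpha_0<\alpha_*<1/\alpha_0$, and let $L\ge L_0(M,\alpha_0)$. For $\alpha\in[\alpha_0,1/\alpha_0]$ and large $n$, Theorem 1.2 and scaling give
$$\mathbb P\big[0\overset{\mathcal L_\alpha}{\longleftrightarrow}B(0,n)^c\big]\le p_\alpha\Big(\frac{n-CL}{CL}\Big).\tag{7.1}$$
The right side tends to $0$ if $\alpha<\alpha_*$. Hence $\alpha_c(D)\ge\alpha_*$.

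Now let $\alpha>\alpha_*$. For $z\in\mathbb Z^3$, a *$z$-loop* is a loop contained in $B(z,\frac14)$ with duration in $(\delta,1)$. Call an edge $\{z,z'\}$ of $\mathbb Z^3$ open if both endpoints have such loops, and all these loops are connected by loops inside the open ball of radius $2$ around the midpoint.

By (B3), the probability that an edge is open for $\mathcal B_\alpha$ tends to $1$ as $\delta\to0$. The connections involve finitely many loops. By Lemma 7.1, the probability for $n^{-1}\mathcal L_\alpha$ is also close to $1$ if $\delta$ is small and $n$ is large.

The range of dependence of the open edges does not depend on $\delta$ or $n$, so they percolate by [LSS]. An infinite open path gives an infinite cluster of $\mathcal L_\alpha$. Hence $\alpha_c(D)\le\alpha_*$. This half of the proof does not need $L$ to be large, and it also applies to the nearest-neighbour walk. ∎

### 7.3 Proof of Theorem 1.3

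For sets $A,A'$ and $u>0$, let $H(u)$ be the event that $\mathcal B_\alpha$ connects their open $u$-neighbourhoods. Let $H_n(u)$ be the same event for $n^{-1}\mathcal L_\alpha$.

Lemma 7.1 gives $\mathbb P[H(u)\setminus H_n(u)]\to0$. If the monotone function $\mathbb P[H(\cdot)]$ is continuous at $u$, Theorem 1.2 gives $\limsup_n\mathbb P[H_n(u)]\le\mathbb P[H(u)]$. So, for all but countably many $u$,
$$\mathbb P[H_n(u)\,\triangle\,H(u)]\to0.\tag{$*$}$$

If $\mathcal K$ meets a product of two open balls, then so does $\mathcal K_n$ with probability tending to $1$, by Lemma 7.1. If $\mathcal K$ misses a product $A\times A'$ of two closed balls, then $H(u)$ fails for small $u$. By $(*)$, $\mathcal K_n$ misses $A\times A'$ with probability tending to $1$. This proves a).

Let $\alpha\in I_0$, and let $\ell\in\mathcal B_\alpha$ have base point $x$. By the Mecke formula and $p_\alpha\to0$, almost surely for every $r>0$ there is $u>0$ such that every chain from $B(x,u)$ to $B(x,r)^c$ contains $\ell$. This has two consequences:

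- if $(x,y)\in\mathcal K$, then $y$ is in the closure of the cluster of $\ell$;
- if $(x,x')\in\mathcal K$ and $x'$ is the base point of another loop $\ell'$, then $\ell$ and $\ell'$ are in the same cluster.

Pass to a subsequence along which a) holds almost surely. Then every limit point of the clusters of $\ell^n$ lies in the closure of the cluster of $\ell$. Also, loops from different Brownian clusters eventually have partners in different lattice clusters. The converse statements follow from Lemma 7.1. Brownian clusters are bounded, and lattice clusters are connected by steps of length $O(1/n)$, so the convergence holds in Hausdorff distance.

It remains to prove that, for every $r>0$,
$$\lim_{\delta\to0}\limsup_{n\to\infty}\mathbb P\left[\begin{array}{c}\text{a cluster of }n^{-1}\mathcal L_\alpha\text{ of diameter at least }r\\ \text{meets }B(0,1/r)\text{ and has no loop in }\mathcal W_\delta\end{array}\right]=0.\tag{7.2}$$
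Such a cluster crosses one of finitely many annuli. We can choose them so that $(*)$ holds for each crossing event and each Brownian crossing probability is less than $1$.

Condition $(*)$ on the absence of loops in $\mathcal W_\delta$, which has positive probability. We find that the probability of a crossing without loops of $\mathcal W_\delta$ converges to its Brownian counterpart. As $\delta\to0$, the latter decreases to the probability of a tail event. This probability is less than $1$, so it is $0$. ∎

### 7.4 Proof of Theorem 1.4

The upper bound follows from (7.1) and (B2). For the lower bound, write $\xi=\xi(\alpha)$, fix $\eta\in(0,1)$, take $b$ large, and put $\delta=b^{-\eta}$.

I) Let $\chi(\delta)$ be the probability that Brownian loops of diameter at most $\delta$ connect $B(0,1)$ to $\partial B(0,2)$. The zero–one argument just given shows that $\chi(\delta)\to0$, as is also noted in [Ga]. These loops have range of dependence $\delta$, so scaling and a Peierls argument improve this to $\chi(\delta)\le Ce^{-c/\delta}$.

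Consider the event that some Brownian cluster contains both a loop of diameter greater than $\delta$ meeting $B(0,2)$ and a loop of diameter greater than $\delta b$ meeting $B(0,2b)$. For large $b$, its probability is at least
$$p_\alpha(2b)-2\chi(\delta)\ge4b^{-\xi-\eta}.$$

II) Call a lattice loop *thick at scale $s$* if its trace in $B(0,4s)$ has capacity at least $\delta^2s$ for the walk. For large $s$, the loops of diameter greater than $\delta s$ that meet $B(0,3s)$ and are not thick have mass at most $C\delta^{-3}e^{-c/\delta}$.

Indeed, such a loop crosses one of $C\delta^{-3}$ annuli with radii $\delta s/16$ and $\delta s/4$. Base the loop at the start of a crossing, as in the proof of [CS, Lemma 2.7]. By Harnack's inequality, the measure of its part up to radius $\delta s/8$ is at most a constant times the law of a walk with some starting distribution. This walk makes $c/\delta$ successive displacements of length $C\delta^2s$. Each has capacity at least $\delta^2s$ with conditional probability at least $c$.

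Let $E_s$ be the increasing event that some cluster of $\mathcal L_\alpha$ contains a loop thick at scale $s$ and a loop thick at scale $bs$. By step I), Lemma 7.1 and the last estimate, $\mathbb P[E_s]\ge b^{-\xi-\eta}$ for all $s\ge s_0(b)$.

III) Put $s_j=s_0b^j$. Let $E$ be the event that $E_{s_j}$ occurs for all $0\le j<k$ and that all vertices of $B(0,4s_0)$ are in one cluster. By the FKG inequality,
$$\mathbb P[E]\ge c(b)\,b^{-(\xi+\eta)k}.$$

For $1\le j<k$, let $N_j$ count the loops of $\mathcal L_\alpha$ based in $B(0,s_j)$ with length in $[s_j^2,2s_j^2]$. These are independent Poisson variables with bounded means. The proof of Lemma 2.2 applies to the walk. It shows that the loops of this kind meeting two given loops thick at scale $s_j$ have mass at least $c\delta^4$.

Take a configuration in $E$. For each $j$, add one such loop joining the two thick loops provided by $E_{s_{j-1}}$ and $E_{s_j}$. The cluster of $0$ then contains a loop thick at scale $s_k$, so the event
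$$H=\{0\overset{\mathcal L_\alpha}{\longleftrightarrow}B(0,c\delta^2s_k)^c\}$$
occurs. The Mecke formula and Hölder's inequality give
$$(c\delta^4)^{k}\,\mathbb P[E]\le\mathbb E\Big[1_H\prod_jN_j\Big]\le C(\eta)^k\,\mathbb P[H]^{1-\eta}.$$
Letting $k\to\infty$ and using monotonicity in $n$, we obtain
$$\liminf_{n\to\infty}\frac{\log\mathbb P[0\overset{\mathcal L_\alpha}{\longleftrightarrow}B(0,n)^c]}{\log n}\ge-\frac1{1-\eta}\Big(\xi+5\eta+\frac{C'(\eta)}{\log b}\Big).$$
Let $b\to\infty$ and then $\eta\to0$. ∎

## 8 Open problems

- Is $\alpha_c=\alpha_*$ for the nearest-neighbour walk on $\mathbb Z^3$? Our proof needs the density of hubs in Proposition 3.2 to be small.
- Can $L_0$ in Theorem 1.2 be chosen uniformly as $\alpha\to0$? This would seem to require direct intersections of large Brownian loops, which our comparison does not use.
- In Theorem 1.4, does $n^{\xi(\alpha)}\,\mathbb P[0\overset{\mathcal L_\alpha}{\longleftrightarrow}B(0,n)^c]$ have a positive limit for $\alpha<\alpha_*$?
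- For spread-out walks, how does the critical killing rate $\kappa_c(\alpha)$ of [CS] behave as $\alpha\downarrow\alpha_*$?
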